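# Nonlinear stability and Landau damping of homogeneous states in the one-dimensional Hartree–Alber equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The one-dimensional Hartree equation with contact interaction, known in oceanography as the Alber equation, has a homogeneous solution for every momentum distribution. A Penrose-type condition decides its linear stability, but the nonlinear problem has remained open. We solve it using the scattering theory of the Zakharov–Shabat operator on a finite-density background. For either sign of the interaction, we prove that solutions are global and that, under the Penrose condition, perturbations of arbitrary size stay bounded for all time. Small localized perturbations undergo Landau damping, with the density decaying as $1/t$. As supplementary results, we show that a growing mode implies nonlinear instability, and that small reflectionless solitons prevent damping when localization is not assumed.

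## 1. Introduction

The self-consistent equation

$$
i\partial_t\gamma=[-\partial_x^2+2g\rho_\gamma,\gamma],\qquad \rho_\gamma(x)=\gamma(x,x),\qquad x\in\mathbb R,\tag{1.1}
$$

is a basic model of an infinitely extended medium in the mean-field approximation. It describes fermions with contact interaction and partially coherent light [1]. In the focusing case $g<0$ it is Alber's equation for random ocean waves [2]. Every function $\gamma=f(-i\partial_x)$ of the momentum is a stationary state. Alber found the dispersion relation governing its linear stability, which is an analog of the one studied by Penrose for plasmas [3].

The nonlinear theory was initiated by Lewin and Sabin. For regular interaction potentials, they proved global existence and orbital stability near thermal states by a free-energy method [4], and scattering in two dimensions [5]. Global existence with contact interaction in two and three dimensions was obtained in Ref. [6], and further scattering and phase-mixing results in dimensions $d\ge2$ in Refs. [7, 8, 9]. For the Alber equation, Athanassoulis, Athanassoulis, Ptashnyk, and Sapsis [10] established local existence and *linear* Landau damping. To our knowledge, the nonlinear counterpart has remained open. There are two obstacles. Free-energy methods need $f$ to be a monotone function of the energy, which ocean spectra are not. Moreover, in one dimension the density decays only as $1/t$, so the self-consistent potential is not integrable in time.

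We use scattering theory on a finite-density background, as in Takahashi's treatment of the static matrix Bogoliubov–de Gennes system [11]. There the self-consistency condition is rewritten with the Jost functions of a Zakharov–Shabat (ZS) operator, in a variable that uniformizes the background spectrum. The contribution of the filled sea then cancels, and only reflection and bound-state data remain. We obtain a similar elimination for the time-dependent problem (1.1). The Penrose condition turns out to guarantee that a uniformization variable exists, and the elimination maps Eq. (1.1) to the same equation *without background*.

The relation to the earlier one-dimensional results is as follows.

| | Ref. [10] | This paper |
|---|---|---|
| Existence | local in time | global, for data of any size |
| Stability | linearized equation | full equation, data of any size |
| Damping | linearized equation | full equation, small localized data |

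Several ingredients are classical. The integrability of the multicomponent equation is due to Manakov [12] and Zakharov [13], and our Lax operator is that of the constrained KP hierarchy [14]. The function $\lambda$ below is familiar from the Benney equations [13, 15]. Trivializing a background by applying a function to the operator is in the spirit of Damanik, Killip, and Simon [16]. The final decay estimate follows Hayashi and Naumkin [17].

The paper is arranged as follows. Section 2 develops the scattering theory and proves global existence [statement (A)]. Section 3 contains the main results, stability [(B)] and Landau damping [(C)]. Sections 4 and 5 show that their hypotheses cannot be omitted, by treating unstable backgrounds [(D)] and reflectionless solitons. Section 6 is a summary. Appendices A and B justify the Lax equation and construct the Jost function.

## 2. Inverse scattering theory

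### 2.1. Self-consistent equation with homogeneous background

We write $D=-i\partial_x$ and $\langle x\rangle=(1+x^2)^{1/2}$. The Hilbert–Schmidt and operator norms on $L^2(\mathbb R)$ are $\|\cdot\|_{\rm HS}$ and $\|\cdot\|_{\rm op}$. Throughout, $g\neq0$ is real, and $f$ is a real function with

$$
\langle v\rangle^2f\in H^2(\mathbb R).\tag{2.1}
$$

No symmetry or monotonicity is assumed. The kernel of $f(D)$ is $\check f(x-y)$, where $\check f(r)=\frac1{2\pi}\int f(v)e^{ivr}dv$. Constants $C$ may depend on $f$ and $g$.

Setting $\gamma=f(D)+Q$ in Eq. (1.1), we get

$$
i\partial_tQ=[D^2+V,Q]+[V,f(D)],\qquad V=2g\rho_Q,\qquad Q(0)=Q_0.\tag{2.2}
$$

We solve this in Duhamel form in the space $\mathcal X$ of self-adjoint operators with

$$
\|Q\|_{\mathcal X}=\|\langle D\rangle Q\langle D\rangle\|_{\rm HS}<\infty .
$$

The Cauchy–Schwarz inequality in momentum space and the algebra property of $H^1$ give

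$$
\|\rho_Q\|_{L^2}\le C\|\langle D\rangle Q\|_{\rm HS},\qquad \|\rho_Q\|_{H^1}\le C\|Q\|_{\mathcal X},\tag{2.3}
$$

$$
\|[V,Q]\|_{\mathcal X}\le C\|V\|_{H^1}\|Q\|_{\mathcal X},\qquad \|[V,f(D)]\|_{\mathcal X}\le C\|V\|_{H^1}.\tag{2.4}
$$

By contraction there is thus a unique local solution, continuous in $\mathcal X$, and it continues as long as its norm stays bounded.

Let $U(t,s)$ be the propagator of $H(t)=D^2+V(t)$, and put $U=U(t,0)$. It is unitary on $L^2$, and bounded and strongly continuous on $H^1$. We have $\gamma(t)=U\gamma(0)U^*$, so $\|\gamma(t)\|_{\rm op}$ is constant.

We will use the Birman–Solomyak inequality [18]. If $A,B$ are self-adjoint, $W$ is bounded and maps the domain of $B$ into that of $A$, and $h$ is a bounded complex Lipschitz function, then

$$
\|h(A)W-Wh(B)\|_{\rm HS}\le \operatorname{Lip}(h)\,\|AW-WB\|_{\rm HS}.\tag{2.5}
$$

### 2.2. Zakharov–Shabat operator in triangular form

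We call a bounded operator *triangular* if it leaves every subspace $L^2(-\infty,a)$ invariant. For a Hilbert–Schmidt operator this means that its kernel vanishes for $x>y$. Let $\mathcal TA$ denote the operator with kernel $\theta(y-x)A(x,y)$, where $\theta$ is the step function. If $A$ is self-adjoint, $T$ is triangular, and both are Hilbert–Schmidt, then

$$
\|\mathcal TA\|_{\rm HS}=2^{-1/2}\|A\|_{\rm HS},\qquad \|A-T\|_{\rm HS}\ge2^{-1/2}\|A\|_{\rm HS}.\tag{2.6}
$$

When $\gamma=\sum_j|q_j\rangle\langle q_j|$, the linear problem associated with Eq. (1.1) is the ZS problem with the row vector $q=(q_j)$:

$$
\begin{pmatrix}D&q\\ gq^\dagger&-D\end{pmatrix}\begin{pmatrix}u\\ w\end{pmatrix}=\frac z2\begin{pmatrix}u\\ w\end{pmatrix}.
$$

Multiply $u$ and $w$ by $e^{izx/2}$ and eliminate $w$ by integrating from $+\infty$. The result is $L_\gamma u=zu$, with

$$
L_\gamma=D-ig\,\mathcal T\gamma,\qquad \operatorname{Im}L_\gamma=-\tfrac g2\gamma.\tag{2.7}
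$$

We take Eq. (2.7) as the definition for infinite rank as well. The domain is $H^1$.

Let $\Gamma(t)=U\Gamma_0U^*$, where either $\Gamma_0\in\mathcal X$ or $\Gamma_0=\gamma(0)$. Let $\chi,\varphi$ be $H^1$ solutions of $i\partial_t\psi=H(t)\psi$. Appendix A shows that

$$
\langle\chi,L_\Gamma\varphi\rangle\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int(2g\rho_\Gamma-V)_x\,\bar\chi\varphi\,dx\,dt.\tag{2.8}
$$

For $\Gamma=\gamma$ the right-hand side vanishes by self-consistency. Hence $L(t):=L_{\gamma(t)}$ obeys

$$
L(t)=UL(0)U^*.\tag{2.9}
$$

### 2.3. Uniformization variable

For the background, $L_{f(D)}=\lambda(D)$, where for $\operatorname{Im}p>0$

$$
\lambda(p)=p+b(p),\qquad b(p)=\frac g{2\pi}\int\frac{f(v)\,dv}{p-v}=\int_0^\infty\beta(r)e^{ipr}dr,\qquad \beta(r)=-ig\check f(-r).\tag{2.10}
$$

By Eq. (2.1), $\langle r\rangle\beta\in L^1$. Thus $b$ and $b'$ are continuous on the closed upper half-plane $\overline{\mathbb H}$ and vanish at infinity. Also $b\in L^2(\mathbb R)$. For $g>0$ and a monochromatic background, $\lambda$ would reduce to the Joukowsky map used in Ref. [11]. In general,

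$$
L(t)=\lambda(D)+\delta L(t),\qquad \delta L=-ig\,\mathcal TQ.
$$

Let $\hat Q(k,v)$ be the momentum-space kernel of $Q$ at $(v+k/2,\,v-k/2)$. The linearization of Eq. (2.2) is

$$
i\partial_t\hat Q=2kv\,\hat Q+\frac g\pi\Big[f\big(v-\tfrac k2\big)-f\big(v+\tfrac k2\big)\Big]\int\hat Q\,dv.\tag{2.11}
$$

For $k>0$, growing modes proportional to $e^{-2ikpt}$ correspond to zeros in $\operatorname{Im}p>0$ of

$$
\mathcal D(k,p)=\frac{\lambda(p+k/2)-\lambda(p-k/2)}k.
$$

The Penrose condition, as used in Ref. [10], reads

$$
\inf_{k>0,\ \operatorname{Im}p>0}|\mathcal D(k,p)|>0.\tag{P}
$$

This condition has a geometric consequence. By continuity, (P) implies that $\lambda$ is injective on $\mathbb R$ and that $\lambda'\ne0$ on $\overline{\mathbb H}$. Fix $R\ge1+\sup|b|$ and put $\zeta(z)=(z+iR)^{-1}$. Then $\zeta\circ\lambda$ is holomorphic on $\mathbb H$, continuous on $\overline{\mathbb H}\cup\{\infty\}$, and injective on the boundary. The Darboux–Picard theorem [19] says that such a function is injective, with a closed Jordan domain as its image.

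Therefore, *under* (P), *$\lambda$ is univalent on $\overline{\mathbb H}$*. We write $\Omega=\lambda(\overline{\mathbb H})$. The inverse $\mu=\lambda^{-1}$ on $\Omega$ is our uniformization variable.

### 2.4. Rational approximation of the uniformization variable

The operator $L$ is not normal, and $\mu$ need not extend analytically beyond $\Omega$, so $\mu(L)$ has no immediate meaning. We use the following substitute.

*Under* (P), *there are polynomials $\Pi_n$ such that $G_n(z)=z+\Pi_n(\zeta(z))$ satisfies*

$$
G_n(\lambda(p))=p+h_n(p),\qquad \operatorname{Lip}(h_n|_{\mathbb R})\to0,\tag{2.12}
$$

*with each $h_n$ bounded.*

To see this, note that $\eta=\mu'-1$ is continuous on $\Omega$, holomorphic in its interior, and zero at infinity. For large $N$, the functions $e_N=iN/(z+iN)$ are bounded by $2$ on $\Omega$, and they tend to $1$ locally uniformly. Hence $\eta e_N^2\to\eta$ uniformly.

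The function $\zeta^{-2}\eta e_N^2$ is continuous on the closed Jordan domain $\zeta(\Omega\cup\{\infty\})$ and holomorphic inside. By Mergelyan's theorem [20] it is a uniform limit of polynomials in $\zeta$. Since $|\zeta|\le1$ on $\Omega$, it follows that $\eta$ is a uniform limit of polynomials divisible by $\zeta^2$. Such a polynomial is the $z$-derivative of a polynomial in $\zeta$. We can therefore arrange $G_n'\to\mu'$ uniformly, and then $h_n'=(G_n'-\mu')(\lambda)\,\lambda'\to0$ uniformly.

### 2.5. Transported momentum and global existence

In this subsection (P) is not assumed. Define

$$
P(t)=UDU^*,\qquad E(t)=P(t)-D.
$$

For $m\in L^2\cap L^\infty$, Duhamel's formula gives

$$
\|m(P)-m(D)\|_{\rm HS}=\Big\|\int_0^tU(t,s)[V(s),m(D)]U(t,s)^*ds\Big\|_{\rm HS}\le C\|m\|_{L^2}\Big|\int_0^t\|V\|_{L^2}ds\Big|.\tag{2.13}
$$

The relations $\gamma(t)=U\gamma(0)U^*$ and (2.9) become

$$
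Q(t)=UQ_0U^*+f(P)-f(D),\tag{2.14}
$$

$$
E(t)=b(D)-b(P)+\delta L(t)-U\,\delta L(0)\,U^*.\tag{2.15}
$$

In particular, $E(t)$ is a self-adjoint Hilbert–Schmidt operator. Write $e(t)=\|E(t)\|_{\rm HS}$. By Eqs. (2.13)–(2.15),

$$
e(t)\le C\|Q_0\|_{\rm HS}+C\Big|\int_0^t\|V\|_{L^2}ds\Big|.\tag{2.16}
$$

Conversely, $e(t)$ controls the solution. The functions $f_j=(v+i)^jf$, $j=0,1,2$, are bounded and Lipschitz. Since $D=P-E$, we have

$$
\begin{aligned}
(D+i)U&=U(D+i)-EU,\\
(D+i)[f(P)-f(D)]&=f_1(P)-f_1(D)-Ef(P),\\
(D+i)[f(P)-f(D)](D+i)&=f_2(P)-f_2(D)-Ef_1(P)-f_1(P)E+Ef(P)E.
\end{aligned}
$$

Inserting these in Eq. (2.14) and using Eq. (2.5), we find

$$
\begin{aligned}
\|Q(t)\|_{\rm HS}&\le\|Q_0\|_{\rm HS}+Ce,\\
\|\langle D\rangle Q(t)\|_{\rm HS}&\le(1+e)\|Q_0\|_{\mathcal X}+Ce,\\
\|Q(t)\|_{\mathcal X}&\le(1+e)^2\|Q_0\|_{\mathcal X}+Ce(1+e).
\end{aligned}\tag{2.17}
$$

The second line is linear in $e$, and it bounds $\|V\|_{L^2}$ by Eq. (2.3). Gronwall's inequality applied to Eq. (2.16) shows that $e$ grows at most exponentially. The third line then rules out blow-up. We have proved the following.

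**(A)** *Assume Eq. (2.1). For either sign of $g$ and every $Q_0\in\mathcal X$, Eq. (2.2) has a unique solution $Q\in C(\mathbb R,\mathcal X)$.*

### 2.6. Integral representation of Jost function

For the damping problem we strengthen Eq. (2.1) to

$$
\langle v\rangle^2f\in H^4(\mathbb R),\tag{2.18}
$$

and we assume that

$$
\varepsilon:=\|Q_0\|_{\mathcal X}+\|\langle x\rangle^2Q_0\langle x\rangle^2\|_{\rm HS}\tag{2.19}
$$

is small. We seek the right Jost function of $L(0)$, with eigenvalue $\lambda(p)$, in the form

$$
\psi(x,p)=e^{ipx}+\int_x^\infty K(x,y)e^{ipy}dy,
$$

where $K$ does not depend on $p$. Appendix B shows that under (P) such a kernel exists, that $W=1+K$ is invertible on $L^2$ and on $H^1$, and that

$$
L(0)W=W\lambda(D),\qquad WDW^{-1}=D+Y_0.\tag{2.20}
$$

Here $Y_0$ is triangular and

$$
\|\langle x\rangle Y_0\langle x\rangle\|_{\rm HS}\le C\varepsilon.\tag{2.21}
$$

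## 3. Stability and damping

### 3.1. Proof of stability

**(B)** *Assume Eq. (2.1) and* (P). *For every $M>0$ there is a constant $C_M$ such that, whenever $Q_0\in\mathcal X$ and $\|f(D)+Q_0\|_{\rm op}\le M$, we have for all $t\in\mathbb R$*

$$
C_M^{-1}\|Q_0\|_{\rm HS}\le\|Q(t)\|_{\rm HS}\le C_M\|Q_0\|_{\rm HS},\qquad 
\|Q(t)\|_{\mathcal X}\le C_M(1+\|Q_0\|_{\rm HS})^2\|Q_0\|_{\mathcal X}.\tag{3.1}
$$

No smallness is required. For fermions, $0\le\gamma\le1$, so one constant serves for all data.

Take $R=1+\sup|b|+|g|M/2$. By Eq. (2.7), the half-plane $\operatorname{Im}z\le-R$ lies in the resolvent set of $L(t)$, and $\|(L(t)+iR)^{-1}\|_{\rm op}\le1$. For $R'>0$,

$$
(D+iR')^{-1}\varphi(x)=-i\int_0^\infty e^{-R'r}\varphi(x+r)\,dr
$$

is triangular. The Neumann series shows that $(L(t)+iR')^{-1}$ is triangular for large $R'$, and analytic continuation extends this to $R'=R$. The same statements hold for $\lambda(D)$. By the resolvent identity,

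$$
T_n(t):=G_n(L(t))-G_n(\lambda(D))
$$

is therefore a triangular Hilbert–Schmidt operator, and

$$
\|T_n(0)\|_{\rm HS}\le C_{n,M}\|Q_0\|_{\rm HS}.
$$

By Eq. (2.9), $G_n(L(t))=UG_n(L(0))U^*$. Together with Eq. (2.12), this gives the key identity

$$
T_n(t)=UT_n(0)U^*+E(t)+h_n(P)-h_n(D).\tag{3.2}
$$

Fix $n$ with $\operatorname{Lip}(h_n)\le1/4$. Since $E(t)$ is self-adjoint and $T_n(t)$ is triangular, Eqs. (2.5) and (2.6) yield

$$
2^{-1/2}e(t)\le\|E(t)-T_n(t)\|_{\rm HS}\le\|T_n(0)\|_{\rm HS}+\tfrac14e(t).
$$

We know from Subsec. 2.5 that $e(t)$ is finite. Hence

$$
e(t)\le3C_{n,M}\|Q_0\|_{\rm HS}\qquad\text{for all }t.
$$

The upper bounds in Eq. (3.1) follow from Eq. (2.17). The lower bound follows by taking $t$ as the initial time, because $\|\gamma(t)\|_{\rm op}$ is constant. This proves (B).

### 3.2. Proof of Landau damping

**(C)** *Assume Eq. (2.18) and* (P). *There is $\varepsilon_0>0$ such that, if the quantity $\varepsilon$ in Eq. (2.19) is at most $\varepsilon_0$, then for all $t\ge0$*

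$$
\|\rho_{Q(t)}\|_{L^\infty}\le\frac{C\varepsilon}{1+t},\qquad \|\rho_{Q(t)}\|_{L^2}\le\frac{C\varepsilon}{(1+t)^{1/2}}.\tag{3.3}
$$

These are the decay rates of the free density. The proof has three steps.

- (I) Use the Jost function to construct a Hilbert–Schmidt operator $\Gamma(t)=U\Gamma_0U^*$ whose ZS operator satisfies the Lax equation (2.9).
- (II) Deduce that $\rho_\Gamma=\rho_Q$, so that $\Gamma$ solves Eq. (1.1) with no background.
- (III) Prove decay for this solution.

*Step (I).* We take $M=\|f\|_{L^\infty}+1$ and let $n\to\infty$ in Eq. (3.2). By Eq. (2.20), $G_n(L(0))=W[D+h_n(D)]W^{-1}$, and therefore

$$
T_n(0)=Y_0+[W,h_n(D)]\,W^{-1}.
$$

The commutator $[W,D]=Y_0W$ is Hilbert–Schmidt. Equations (2.5) and (2.12) thus give $T_n(0)\to Y_0$ and $h_n(P)-h_n(D)\to0$ in Hilbert–Schmidt norm. Consequently

$$
Y(t):=UY_0U^*+E(t)=\lim_{n\to\infty}T_n(t)\tag{3.4}
$$

is triangular at every time. Define

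$$
\Gamma(t)=\frac ig\,[Y(t)-Y(t)^*].
$$

Triangularity means that $Y=-ig\,\mathcal T\Gamma$. Since $E$ is self-adjoint, it drops out of $\Gamma$. Equation (3.4) then says

$$
\Gamma(t)=U\Gamma_0U^*,\qquad L_{\Gamma(t)}=D+Y(t)=UL_{\Gamma_0}U^*.\tag{3.5}
$$

By Eq. (2.21), the self-adjoint operator $A=\langle x\rangle\Gamma_0\langle x\rangle$ satisfies $\|A\|_{\rm HS}\le C\varepsilon$. It need not be positive.

*Step (II).* We first check that $\Gamma(t)$ has a density. Let

$$
J=x-2tD=-2t\,e^{ix^2/4t}De^{-ix^2/4t},
$$

and let $\varphi(t)=U\varphi_0$ with $\|\langle x\rangle\varphi_0\|_{L^2}\le1$. The operator $J$ commutes with $i\partial_t-D^2$, and $[J,V]=2itV_x$. Hence, for $0\le t_0<t$,

$$
\|\varphi\|_{L^\infty}^2\le\frac{\|J\varphi\|_{L^2}}{2t},\qquad 
\|J\varphi(t)\|_{L^2}\le\|J\varphi(t_0)\|_{L^2}+2\int_{t_0}^ts\,\|V_x\|_{L^2}\|\varphi\|_{L^\infty}ds.\tag{3.6}
$$

These hold first for $\varphi_0\in H^1$, and then in general by density. Taking suprema over the allowed $\varphi_0$, define

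$$
a(t)=\sup t^{1/2}\|\varphi(t)\|_{L^\infty},\qquad j(t)=\sup\|J\varphi(t)\|_{L^2}.
$$

By (B), $\|V(t)\|_{H^1}\le C\varepsilon$. So Eq. (3.6) shows that $a$ and $j$ are locally bounded, and at most $C$ on $(0,1]$.

Diagonalize $A=\sum_l\alpha_l|u_l\rangle\langle u_l|$ with orthonormal $u_l$, and put $\varphi_l=U\langle x\rangle^{-1}u_l$. Then $\rho_\Gamma=\sum_l\alpha_l|\varphi_l|^2$. Bessel's inequality gives

$$
\sum_l|\varphi_l(t,x)|^2\le a(t)^2/t .
$$

We also have $(|\varphi_l|^2)_x=t^{-1}\operatorname{Im}(\bar\varphi_lJ\varphi_l)$. The Cauchy–Schwarz inequality in $l$ now yields

$$
\|\rho_\Gamma\|_{L^\infty}\le\frac{a^2}t\|A\|_{\rm HS},\qquad 
\|\rho_\Gamma\|_{L^2}\le\frac a{t^{1/2}}\|A\|_{\rm HS},\qquad 
\|(\rho_\Gamma)_x\|_{L^2}\le\frac{aj}{t^{3/2}}\|A\|_{\rm HS}.\tag{3.7}
$$

Approximate $A$ in Hilbert–Schmidt norm by finite-rank operators with Schwartz kernels. The corresponding $\Gamma_0$ belong to $\mathcal X$. By Eq. (3.7), their densities converge in $H^1$, locally uniformly in $t>0$. Hence $\rho_\Gamma\in C((0,\infty),H^1)$, and Eq. (2.8) holds for our $\Gamma$ when $0<t_1<t_2$.

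The left-hand side of Eq. (2.8) vanishes by Eq. (3.5). The values of $\chi$ and $\varphi$ at any one time are arbitrary, so $(2g\rho_\Gamma-V)_x=0$. Both functions are in $L^2$, and we conclude that

$$
V=2g\rho_Q=2g\rho_\Gamma\qquad(t>0).\tag{3.8}
$$

Thus the background has disappeared from the self-consistency condition.

*Step (III).* Equations (3.7) and (3.8) give

$$
\|V\|_{L^\infty}\le C\varepsilon a^2t^{-1},\qquad \|V_x\|_{L^2}\le C\varepsilon aj\,t^{-3/2}.\tag{3.9}
$$

Inserting this in Eq. (3.6), we obtain for $t\ge1$

$$
j(t)\le C_0+C\varepsilon\int_1^ta^2j\,\frac{ds}s.\tag{3.10}
$$

To estimate $a$, let $F(t,\xi)$ be the unitary Fourier transform of $e^{itD^2}\varphi(t)$. Put $\mathcal M=\exp(-i\partial_\xi^2/4t)$ and $w=\mathcal MF$. Then

$$
\varphi(t,x)=(2it)^{-1/2}e^{ix^2/4t}\,w(t,x/2t),\qquad \|F_\xi\|_{L^2}=\|w_\xi\|_{L^2}=\|J\varphi\|_{L^2}.
$$

From $|e^{iy^2/4t}-1|\le\min(2,y^2/4t)$ and the Cauchy–Schwarz inequality, we have

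$$
\|(\mathcal M^{\pm1}-1)h\|_{L^\infty}\le Ct^{-1/4}\|h_\xi\|_{L^2}.\tag{3.11}
$$

With $\tilde V(t,\xi)=V(t,2t\xi)$, the equation for $F$ is

$$
i\partial_tF=\mathcal M^{-1}(\tilde Vw)=\tilde VF+\tilde V(\mathcal M-1)F+(\mathcal M^{-1}-1)(\tilde Vw).
$$

Since $\tilde V$ is real, the term $\tilde VF$ does not change $|F|$. We have $\|\tilde V_\xi\|_{L^2}=(2t)^{1/2}\|V_x\|_{L^2}$ and $\|w\|_{L^\infty}\le\sqrt2\,a$. By Eqs. (3.9) and (3.11), the last two terms are therefore bounded in $L^\infty$ by $C\varepsilon a^2j\,t^{-5/4}$. Also $\|F(1)\|_{L^\infty}\le C$ by the Sobolev inequality. Using Eq. (3.11) once more to pass from $F$ to $w$, and enlarging $C_0$ if necessary, we get

$$
a(t)\le C_0+C_0t^{-1/4}j(t)+C\varepsilon\int_1^ta^2j\,\frac{ds}{s^{5/4}}.\tag{3.12}
$$

Substitute Eq. (3.10) for $j(t)$ in the second term. The right-hand sides of Eqs. (3.10) and (3.12) are then continuous in $t$. Suppose that on $[1,t]$

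$$
j(s)\le2C_0s^{1/8},\qquad a(s)\le2C_0+2C_0^2.
$$

For small $\varepsilon$, the two right-hand sides are strictly below these bounds. By continuity, the bounds hold for all $s\ge1$.

Equations (3.7) and (3.8) now give Eq. (3.3) for $t\ge1$. For $t\le1$ it follows from (B) and Eq. (2.3). This proves (C).

## 4. Unstable backgrounds

We next show that a growing mode destroys the conclusion of (B). The argument follows the scheme of Guo and Strauss [21].

**(D)** *Assume Eq. (2.1), and suppose that $\mathcal D(k,p)=0$ for some $k>0$ and $\operatorname{Im}p>0$. Then there are $c>0$ and data $Q_0$, arbitrarily small in $\mathcal X$, with $\sup_{t>0}\|Q(t)\|_{\rm HS}\ge c$. If $f\ge0$, the data can be chosen with $\gamma(0)\ge0$.*

### 4.1. Growth of the linearized flow

We have $\mathcal D\to1$ as $k+|p|\to\infty$. Hence the supremum $\sigma_*$ of $2k\operatorname{Im}p$ over the zeros is positive and finite. Put

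$$
\sigma=\tfrac54\sigma_*,\qquad \sigma_1=\tfrac34\sigma_* .
$$

By compactness, $|\mathcal D|$ is bounded below on the set $2k\operatorname{Im}p\ge\sigma$.

By Eq. (2.11), the Laplace transform in time of the linearized density at wave number $k>0$ equals that of the free density divided by $\mathcal D$. Negative $k$ are obtained by conjugation. Plancherel's theorem and Eq. (2.3) give

$$
\int_0^\infty e^{-2\sigma t}\|\rho\|_{H^1}^2dt\le C\|Q_0\|_{\mathcal X}^2.
$$

By Duhamel's formula and Eq. (2.4), the linearized flow on $\mathcal X$ has norm at most $Ce^{\sigma t}$.

### 4.2. Growing wave packet

By Hurwitz's theorem, there are a compact interval $I\subset(0,\infty)$ and a measurable choice of zeros $p(k)$, $k\in I$, lying in a compact subset of $\mathbb H$, with $2k\operatorname{Im}p(k)\ge\sigma_1$. Let $S_+$ have the momentum kernel $1_I(k)/(p(k)-v)$, and put $S=S_+-S_+^*$.

The linearized solution $Q_{\rm lin}$ with initial value $[S,f(D)]$ is, for $k>0$,

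$$
\hat Q_{\rm lin}=1_I(k)\,\frac{f(v-k/2)-f(v+k/2)}{p(k)-v}\,e^{-2ikp(k)t}.
$$

Its norms in $\mathcal X$ and in the Hilbert–Schmidt class are comparable, uniformly in $t$. The function $m(t)=\delta\|Q_{\rm lin}(t)\|_{\rm HS}$ satisfies

$$
m(s)\le e^{-\sigma_1(t-s)}m(t)\qquad(s\le t).
$$

For small $\delta>0$, choose

$$
\gamma(0)=(1+\delta S)f(D)(1+\delta S)^*,\qquad Q_0=\delta Q_{\rm lin}(0)-\delta^2Sf(D)S.
$$

The last term belongs to $\mathcal X$, because $\langle D\rangle S$ is bounded by Schur's test and $f(D)S\langle D\rangle$ is Hilbert–Schmidt. As long as $\|Q\|_{\mathcal X}\le2\delta\|Q_{\rm lin}\|_{\mathcal X}$, Eq. (2.4) and $\sigma<2\sigma_1$ imply

$$
\|Q(t)-\delta Q_{\rm lin}(t)\|_{\mathcal X}\le C\delta^2e^{\sigma t}+C\int_0^te^{\sigma(t-s)}m(s)^2ds\le Cm(t)^2.
$$

This bootstrap remains valid until $m(t)$ reaches a small constant $m_0$ independent of $\delta$. At that time $\|Q(t)\|_{\rm HS}\ge m_0/2$, which proves (D).

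## 5. Reflectionless solitons

Statement (C) fails if smallness is required only in $\mathcal X$. The obstruction is a self-consistent reflectionless potential of the type known from Refs. [11, 22, 23]. Its role is similar to that of small BGK waves in plasmas [24].

Assume Eq. (2.18). For $0<\kappa\le1$, set

$$
Q_\kappa(x,y)=\frac{q(x-y)}{\cosh\kappa x\,\cosh\kappa y},\qquad 
q(r)=-\frac{\kappa^2}g-\kappa\int_0^r\sinh(\kappa s)\,\check f(s)\,ds.\tag{5.1}
$$

Then $V=-2\kappa^2\operatorname{sech}^2\kappa x$. Write $r=x-y$ and

$$
\Phi=(\tanh\kappa x+\tanh\kappa y)\operatorname{sech}\kappa x\operatorname{sech}\kappa y .
$$

The kernels of $[D^2+V,Q_\kappa]$ and $[V,f(D)]$ are, respectively,

$$
2\kappa q'(r)\,\Phi\qquad\text{and}\qquad 2\kappa^2\sinh(\kappa r)\check f(r)\,\Phi .
$$

They cancel, so $Q_\kappa$ is a stationary solution of Eq. (2.2).

Integration along the diagonal gives

$$
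\|Q_\kappa\|_{\mathcal X}^2\le\frac C\kappa\int(1+\kappa|r|)e^{-2\kappa|r|}\big(|q|^2+|q'|^2+|q''|^2\big)\,dr.
$$

Using $|\sinh\kappa s|\le\kappa|s|e^{\kappa|s|}$ and Minkowski's inequality, we bound the integral by $C\kappa^3$. Thus $\|Q_\kappa\|_{\mathcal X}\le C\kappa$, although the density never decays.

The state can also be written as

$$
f(D)+Q_\kappa=\int f(v)|\psi_v\rangle\langle\psi_v|\frac{dv}{2\pi}+\nu|\phi\rangle\langle\phi|,\qquad \nu=-\frac2g\operatorname{Im}\lambda(i\kappa).
$$

Here $\psi_v=e^{ivx}(v+i\kappa\tanh\kappa x)/(v+i\kappa)$ are the scattering states and $\phi=\sqrt{\kappa/2}\operatorname{sech}\kappa x$ is the bound state. As in Ref. [11], self-consistency fixes the filling rate $\nu$ of the bound state. For $f\ge0$ the state is non-negative if $g<0$. The same holds for $g>0$ if $f(0)>0$ and $\kappa$ is small, since $\nu\to f(0)$ as $\kappa\to0$.

## 6. Summary and perspective

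We have shown that Alber's linear stability criterion governs the full equation (1.1). Solutions are global for every background satisfying Eq. (2.1). Under (P), perturbations of any size remain bounded, and small localized perturbations are damped at the free rate. A growing mode, on the other hand, produces nonlinear instability. The mechanism behind the positive results is the univalence of $\lambda$, which allows the background to be eliminated from the self-consistency condition [Eqs. (3.2) and (3.8)].

We have not treated the marginal case in which (P) fails without a growing mode, discontinuous distributions such as the zero-temperature Fermi sea, or interactions of finite range. For large localized data we expect a resolution into solitons of the form (5.1), their Galilean boosts, and radiation. Proving this would require including the bound states of $L(0)$ in Eq. (2.20).

## Appendix A. Justification of the Lax equation

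For a Schwartz kernel $Q$, differentiation of the step function gives

$$
[D^2,\mathcal TQ]=\mathcal T[D^2,Q]+2(\rho_Q)_x.
$$

Consequently, when $Q(t)$ evolves freely,

$$
\partial_t\mathcal TQ+i[D^2,\mathcal TQ]=2i(\rho_Q)_x.\tag{A.1}
$$

Since $(\mathcal TQ\varphi)_x=-\rho_Q\varphi+\mathcal T(\partial_xQ)\varphi$, the operator $\mathcal TQ$ is bounded on $H^1$ with norm at most $C\|Q\|_{\mathcal X}$. The same holds for its adjoint. Thus $[D^2,\mathcal TQ]$ and $(\rho_Q)_x$ are bounded forms on $H^1\times H^1$, depending continuously on $Q\in\mathcal X$. By density, Eq. (A.1) extends to all data in $\mathcal X$ as an identity of forms.

The operator $\mathcal Tf(D)$ commutes with $D^2$, and $\mathcal T[V,\Gamma]=[V,\mathcal T\Gamma]$ because $V$ is a multiplication operator. The source term $-i[V,\Gamma]$ is continuous in $\mathcal X$ by Eq. (2.4). Duhamel's formula therefore gives, for both kinds of $\Gamma$ in Eq. (2.8),

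$$
\partial_t\mathcal T\Gamma+i[H,\mathcal T\Gamma]=2i(\rho_\Gamma)_x .
$$

For $H^1$ solutions $\chi,\varphi$, whose time derivatives lie in $H^{-1}$, the product rule yields

$$
\frac d{dt}\langle\chi,\mathcal T\Gamma\varphi\rangle=2i\int(\rho_\Gamma)_x\,\bar\chi\varphi\,dx.
$$

Finally, $\varphi_x$ solves the Schrödinger equation with source $V_x\varphi\in L^2$, so

$$
\frac d{dt}\langle\chi,D\varphi\rangle=-\int V_x\,\bar\chi\varphi\,dx.
$$

The last two formulas combine to give Eq. (2.8).

## Appendix B. Existence of the integral representation of Jost function

For a bounded operator $W$ with $Z=[D,W]$ bounded, we have

$$
[e^{irD},W]=i\int_0^re^{isD}Ze^{i(r-s)D}ds.
$$

Equation (2.10) then gives $[\lambda(D),W]=\Lambda Z$, where

$$
\Lambda Z=Z+i\int_0^\infty\!\!\int_0^\infty\beta(s+s')\,e^{isD}Ze^{is'D}\,ds\,ds'.
$$

The symbol of $\Lambda$ is the divided difference

$$
1+i\iint\beta(s+s')e^{isp+is'p'}ds\,ds'=\frac{\lambda(p)-\lambda(p')}{p-p'}.
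$$

By Subsec. 2.3 it has no zero on $\overline{\mathbb H}\times\overline{\mathbb H}$. By Eq. (2.18), $\langle r\rangle^3\beta\in L^1$, so $\beta(s+s')$ is integrable on the quadrant with weight $(1+s)(1+s')$.

The Wiener–Gelfand theorem [25] states that, in this weighted convolution algebra, the unit plus an integrable function is invertible if its symbol has no zero on $\overline{\mathbb H}\times\overline{\mathbb H}$. Therefore

$$
\Lambda^{-1}Z=Z+\int_0^\infty\!\!\int_0^\infty\alpha(s,s')\,e^{isD}Ze^{is'D}ds\,ds',\qquad \iint(1+s)(1+s')|\alpha|<\infty.\tag{B.1}
$$

Write triangular kernels as $A[x,r]=A(x,x+r)$ with $r>0$, and define

$$
|A|_\infty=\int_0^\infty(1+r)\sup_x|A[x,r]|\,dr,\qquad |A|_1=\int_0^\infty\!\!\int(1+r)\,|A[x,r]|\,dx\,dr.
$$

These norms satisfy $|AB|_\infty\le|A|_\infty|B|_\infty$ and $|AB|_1\le|A|_1|B|_\infty$. By Schur's test, $|A|_\infty$ bounds the operator norms of $A$ and of $\langle x\rangle^{-1}A\langle x\rangle$.

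The operator $e^{isD}Ze^{is'D}$ has kernel $Z(x+s,y-s')$. By Eq. (B.1), $\Lambda^{-1}$ therefore preserves triangularity, and it is bounded both for $|\cdot|_1$ and for $\|\langle x\rangle\cdot\langle x\rangle\|_{\rm HS}$. The Cauchy–Schwarz inequality and Eq. (2.19) give $|\delta L(0)|_1\le C\varepsilon$.

Now consider the system

$$
Z=-\Lambda^{-1}\big[\delta L(0)(1+K)\big],\qquad K[x,r]=-i\int_x^\infty Z[x',r]\,dx'.\tag{B.2}
$$

The second equation implies $|K|_\infty\le|Z|_1$. For small $\varepsilon$, Eq. (B.2) is thus a contraction for $K$, and its solution satisfies $|K|_\infty\le C\varepsilon\le1/2$. The Neumann series shows that $W=1+K$ has a triangular inverse and that $\langle x\rangle^{-1}W^{\pm1}\langle x\rangle$ are bounded.

The first equation in (B.2) then gives

$$
\|\langle x\rangle Z\langle x\rangle\|_{\rm HS}\le C\varepsilon.
$$

The second says that $[D,W]=Z$. In particular, $W$ and $W^{-1}$ preserve $H^1$. Hence

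$$
[\lambda(D),W]=\Lambda Z=-\delta L(0)W,
$$

which is the first relation in Eq. (2.20). The second holds with $Y_0=-ZW^{-1}$. This operator is triangular and satisfies Eq. (2.21).
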